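\documentclass{article}
\usepackage{amsmath,amssymb,latexsym}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}

\newcommand{\bprf}{\noindent{\bf Proof}.\hspace{2mm}}
\newcommand{\eprf}{\hspace*{\fill}$\Box$\medskip}
\newcommand{\Det}{\mbox{-}\mathrm{Det}}
\newcommand{\TD}{\mbox{-}\mathrm{TD}}
\newcommand{\CA}{\mbox{-}\mathsf{CA}_{0}}
\newcommand{\KP}{\mathsf{KP}}
\newcommand{\Hull}{\mathrm{Hull}}
\newcommand{\Th}{\mathrm{Th}}

\title{Collapsing nonstandard levels:\\
Turing determinacy in the arithmetical hierarchy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For each $n\geq 3$ we show that Turing determinacy for $\Sigma^{0}_{n+1}$ sets
is equivalent over $\Pi^{1}_{1}\CA$ to the determinacy of $\Sigma^{0}_{n}$ games.
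In particular this fixes the strength of $\Sigma^{0}_{4}$ Turing determinacy,
which was left open by Montalb\'an and Shore.
\end{abstract}

\section{Introduction}

\emph{Turing determinacy} for a pointclass $\Gamma$, written $\Gamma\TD$, says that
every set of reals in $\Gamma$ closed under Turing equivalence either includes a cone
$\{y: x\leq_{T}y\}$ or is disjoint from one. We then call $x$ a \emph{base} for the set.
D.~A.~Martin \cite{Martin68} derived it from the determinacy of games, $\Gamma\Det$.
The converse is known for analytic sets, cf.\ \cite{Harrington}, and, by a theorem of Woodin,
in $L(\mathbb{R})$. For Borel sets both principles are theorems of $\mathsf{ZFC}$,
and the converse becomes a question about their strength.

On the side of games the strength is known exactly, by P.~Welch \cite{Welch11,Welch15}
for $\Sigma^{0}_{3}$ and by S.~Hachtman \cite{Hachtman17} for $\Sigma^{0}_{n}$ with $n\geq 4$.
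On the side of cones there have been only bounds.
Martin's argument gives $\Sigma^{0}_{n+1}\TD$ from $\Sigma^{0}_{n}\Det$.
H.~Friedman's method \cite{Friedman}, as sharpened by Martin \cite{MartinBook}, shows that
$\Sigma^{0}_{5}\TD$ is unprovable in second-order arithmetic, and that higher levels
require iterated power sets.
A.~Montalb\'an and R.~Shore \cite{MS} studied the levels up to $\Sigma^{0}_{5}$.
They derived $\Pi^{1}_{1}\CA$ from $\Delta^{0}_{4}\TD$ with the help of some induction,
and showed that $\Delta^{0}_{5}\TD$ is already beyond second-order arithmetic.
For $\Sigma^{0}_{4}\TD$ this left open the whole interval between
$\Pi^{1}_{1}\CA$ and $\Pi^{1}_{3}\CA$.
To our knowledge Martin's implication has not been reversed for any $n\geq 3$.
We reverse it for all of them.

The paper is arranged as follows.
Section \ref{sect:hull} names the elements of a $\Sigma_{2}$-Skolem hull uniformly.
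Section \ref{sect:theory} introduces complete theories of levels of $L$ and quotes
the two determinacy theorems that we need.
In section \ref{sect:descent} we compute descending sequences in ill-founded models of
these theories. The following theorem is then deduced in section \ref{sect:proof}.

\begin{theorem}\label{th:main}
For each $n\geq 3$, $\Pi^{1}_{1}\CA$ proves that for every real $p$
\[
\Sigma^{0}_{n+1}(p)\TD\ \Longleftrightarrow\ \Sigma^{0}_{n}(p)\Det .
\]
\end{theorem}
{\bf Remark}.
Thus the equivalence holds for both the lightface and the boldface principles.
It fails for $n=2$, since $\Sigma^{0}_{3}\TD$ is provable in $\mathsf{ATR}_{0}$ \cite{MS},
while $\Sigma^{0}_{2}\Det$ is not provable in $\Pi^{1}_{1}\CA$ \cite{Tanaka}.
By \cite{Welch11} it also follows that $\Sigma^{0}_{4}\TD$ is not provable in $\Delta^{1}_{3}\CA$.
\medskip

Our use of Skolem hulls resembles T.~Arai's description of countable ordinals \cite{Arai}.
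He forms $\Sigma_{n}$-Skolem hulls from least witnesses, collapses them,
and recognizes the cardinals of a level through the critical points of the collapses.
We consider the \emph{nonstandard} levels $L_{s}$ of a model whose standard ordinals have
supremum $\beta$, and we compare $L_{s}$ with the true $L_{\beta}$.
A disagreement leads to a smaller nonstandard ordinal.
If there is no disagreement, then for $n=3$ the $\Sigma_{2}$-hull of $L_{s}$ collapses to a
standard level. For $n\geq 4$, $\beta$ behaves like a critical point: a long ramified hierarchy over
$L_{\beta}$ lifts to $L_{s}$, which forces $\beta$ to be a cardinal in that hierarchy.
In both cases we obtain the ordinal that makes $\Sigma^{0}_{n}$ games determined.

Several ingredients are borrowed. Working with theories of pointwise definable levels is Friedman's idea.
The comparison of $\Sigma_{2}$-theories comes from Welch's lower bound for games,
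the naming of witnesses by stable ordinals is in the spirit of \cite{FW},
and the use of unranked trees comes from Hachtman's lower bound.
Those lower bounds use games which are not Turing invariant.
We replace them by the invariant statement ``$y$ has the degree of a theory of a level, and the
$(n-3)$-th jump of $y$ computes no descending sequence in its model''.
Degrees that falsify this statement are supplied by Proposition \ref{prp:bound} below.

We begin with the easy half of the theorem, which is Martin's.

\begin{proposition}\label{prp:martin}
For $n\geq 2$, $\Sigma^{0}_{n}(p)\Det$ implies $\Sigma^{0}_{n+1}(p)\TD$.
\end{proposition}
\bprf
Let $X=\bigcup_{i}X_{i}$ be invariant, with the $X_{i}$ uniformly $\Pi^{0}_{n}(p)$.
Player I plays $(i,e)$ and then a real $x$, while II plays a real $y$.
I wins iff $x\in X_{i}$ and $y=\Phi_{e}^{x}$.
With the roles exchanged this is a $\Sigma^{0}_{n}(p)$ game.
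If $\sigma$ wins for I and $\sigma\leq_{T}y$, then the reply $x$ to $y$ satisfies $y\equiv_{T}x\in X$.
Let $\tau$ win for II, and suppose $\tau\leq_{T}x\in X_{i}$.
By the recursion theorem there is an $e$ such that $\Phi_{e}^{x}$ is the reply of $\tau$ to $(i,e),x$.
Then I wins this play, which is absurd.
\eprf

The next proposition combines the pointed trees of Sacks \cite{Sacks} with the
domination argument of Miller and Martin \cite{MM}.

\begin{proposition}\label{prp:bound}
Let $\mathcal{I}$ be a countable Turing ideal. There is a real $y$ which computes every member of
$\mathcal{I}$, and such that every $y$-computable $f:\omega\to\omega$ is bounded by a function in $\mathcal{I}$.
\end{proposition}
\bprf
A perfect binary tree is \emph{pointed} if each of its branches computes it.
We build a decreasing sequence of pointed trees in $\mathcal{I}$, starting from $2^{<\omega}$.

Given $P$ and $z\in\mathcal{I}\cap 2^{\omega}$, keep the branches that turn in the direction $z(m)$ at
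their $2m$-th splitting, for all $m$. The new tree is computable from $P\oplus z$, and each of its
branches computes $P\oplus z$.

Given $P$ and an index $e$, ask whether there are $t\in P$ and $m$ such that $\Phi_{e}^{t'}(m)$ diverges
for all $t'\supset t$ in $P$. If so, keep the branches through $t$.
If not, $P$ computes a perfect subtree on whose $m$-th splitting level all the
computations $\Phi_{e}^{t}(m)$ converge. The maximum of their values is a $P$-computable bound.
In both cases the new tree is $P$-computable, hence pointed.

Treat every $z$ and $e$, and let $y$ be a common branch.
The construction is arithmetical in an enumeration of $\mathcal{I}$.
\eprf

\section{$\Sigma_{2}$-Skolem hulls}\label{sect:hull}

From now on we fix a real $p$ and argue in $\Pi^{1}_{1}\CA$.
We write $L_{\alpha}$ for $L_{\alpha}[p]$, and formulae are in the language $\{\in,\dot{p}\}$.
Our base theory proves that $L_{\alpha}$ exists for each countable well-order $\alpha$,
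that admissible ordinals are unbounded, and that every nonempty $\Pi^{1}_{1}(p)$ set of reals has a
member in some $L_{\alpha}$ (Shoenfield's theorem), cf.\ \cite[Chapter VII]{Simpson}.
$\KP$ includes Infinity and Foundation for all formulae.

A \emph{level} is a structure $L_{\alpha}$ with $\alpha>\omega$ a limit.
It is \emph{locally countable} if it satisfies that every set is countable.
We use condensation and the $\Sigma_{1}$-Skolem function $h$, cf.\ \cite{Devlin}.
The partial function $h$ has a parameter-free $\Sigma_{1}$-definition, the same in all levels, and
\[
x\in\Hull(x):=\{h(m,x):m<\omega\}\prec_{\Sigma_{1}}L_{\alpha}.
\]

\begin{proposition}\label{prp:trans}
If $L_{\alpha}$ is locally countable and $x\in L_{\alpha}$, then $\Hull(x)=L_{\gamma}$ for some $\gamma\leq\alpha$.
\end{proposition}
\bprf
With each nonempty set the hull contains a map from $\omega$ onto it.
So the hull is transitive and coincides with its Mostowski collapse.
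\eprf

\begin{definition}\label{df:name}
{\rm In a level $L_{\alpha}$, call $\sigma<\alpha$ \emph{stable} if $L_{\sigma}$ is closed under $h$.
For a $\Sigma_{2}$-sentence $\varphi\equiv\exists x\,\pi(x)$ with $\pi\in\Pi_{1}$, and for $m<\omega$, let
\begin{eqnarray*}
D_{\varphi}(\sigma) & :\Leftrightarrow &
\sigma\mbox{ is stable}\ \land\ L_{\sigma}\not\models\varphi\ \land\
\exists i\,\exists x\,[x=h(i,\sigma)\land\pi(x)],\\
N_{\varphi,m}(x) & :\Leftrightarrow & \exists\sigma\,[D_{\varphi}(\sigma)\land x=h(m,\sigma)].
\end{eqnarray*}
An element that satisfies some $N_{\varphi,m}$ is said to be \emph{named}.}
\end{definition}

Stability is a $\Pi_{1}$-property, so these formulae are $\Sigma_{2}$.
The ordinal $0$ is stable, and $\sigma>0$ is stable iff $L_{\sigma}\prec_{\Sigma_{1}}L_{\alpha}$.
The stable ordinals are closed in $\alpha$.

\begin{lemma}\label{lem:name}
The following are provable in $\KP$.
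\begin{enumerate}
\item\label{lem:name1}
In any level, each $N_{\varphi,m}$ has at most one solution.
\item\label{lem:name2}
In a locally countable level $L_{\alpha}$, the named elements form a level
$L_{\zeta}\prec_{\Sigma_{2}}L_{\alpha}$ with $\zeta\leq\alpha$.
\end{enumerate}
\end{lemma}
\bprf
\ref{lem:name}.\ref{lem:name1}.
Suppose $D_{\varphi}(\sigma)$, and let $\sigma'>\sigma$ be stable.
The witness $h(i,\sigma)$ lies in $L_{\sigma'}$ and satisfies $\pi$ there.
So $L_{\sigma'}\models\varphi$, and $D_{\varphi}(\sigma')$ fails.

\ref{lem:name}.\ref{lem:name2}.
Let $\varphi$ be true in $L_{\alpha}$, and let $x$ be its $<_{L}$-least witness.
Let $\sigma$ be the largest stable ordinal with $x\notin L_{\sigma}$.
A witness in the sense of $L_{\sigma}$ would be a smaller witness in $L_{\alpha}$,
so $L_{\sigma}\not\models\varphi$.
By Proposition \ref{prp:trans}, $\Hull(\sigma)=L_{\gamma}$, where $\gamma>\sigma$ is stable or equal to $\alpha$.
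Hence $x\in\Hull(\sigma)$, and $D_{\varphi}(\sigma)$ holds. Write $\sigma_{\varphi}$ for this $\sigma$.

The named elements form the union of the levels $\Hull(\sigma_{\varphi})$.
This union is a level $L_{\zeta}\prec_{\Sigma_{1}}L_{\alpha}$.
Now let $L_{\alpha}\models\exists x\,\pi(x,a)$, where $\pi\in\Pi_{1}$ and $a$ is named by $N$.
Contract the existential quantifiers of $\exists a\exists x[N(a)\land\pi(x,a)]$ into one,
and call the resulting sentence $\psi$.
Then $\Hull(\sigma_{\psi})$ contains a tuple witnessing $\psi$.
By \ref{lem:name}.\ref{lem:name1} its component for $a$ is the given $a$.
So its component for $x$ is a witness in $L_{\zeta}$, and the Tarski--Vaught test applies.
\eprf

\begin{proposition}\label{prp:alpha}
Each real $x\in L$ lies in an admissible level $L_{\alpha}$ which is locally countable and pointwise
definable, and over which a map from $\omega$ onto $L_{\alpha}$ is definable.
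\end{proposition}
\bprf
Choose an infinite $\gamma$ such that $x\in L_{\gamma}$ and $L_{\gamma}$ is countable in $L_{\gamma+\omega}$.
The least one with $x\in L_{\gamma}$ will do. Let $\alpha$ be the least admissible ordinal above $\gamma$.
An uncountable cardinal of $L_{\alpha}$ would be admissible and above $\gamma$, so $L_{\alpha}$ is locally countable.
$\Hull(\gamma)$ is transitive and $\Sigma_{1}$-elementary, hence admissible, hence equal to $L_{\alpha}$.
This gives the surjection.

The definable elements form a transitive $L_{\xi}\prec L_{\alpha}$.
If $\xi<\alpha$, then $L_{\xi}$, and so also $L_{\alpha}$, would satisfy that every set belongs to an admissible level.
This is false of $\gamma$.
\eprf

\section{Theories of levels}\label{sect:theory}

By a \emph{model} we mean an $\omega$-model $M$ of $\KP+(V=L)$ in which $\dot{p}$ denotes $p$.
An ordinal of $M$ is \emph{standard} if its predecessors are well-ordered.
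Let $\beta=\beta(M)$ be the order type of the standard ordinals. We identify
$\bigcup_{\xi<\beta}L_{\xi}^{M}$ with $L_{\beta}$.

By Ville's lemma the well-founded part of $M$ is admissible, cf.\ \cite{Barwise}.
Hence $L_{\beta}$ is admissible, and a tree in the well-founded part of $M$ which is really well-founded has a
rank function in $M$ with standard values.
If $M$ is ill-founded, we have \emph{overspill}: a formula that holds of all standard ordinals
holds of some nonstandard one.

\begin{definition}
{\rm
\begin{enumerate}
\item
An ill-founded model is \emph{nested} if below each of its nonstandard ordinals there are a nonstandard $s$ and a
standard $\zeta$ such that $M\models L_{\zeta}\prec_{\Sigma_{2}}L_{s}$.
\item
For $k\geq 1$, a limit ordinal $\theta$ is \emph{$k$-ranked} if $L_{\theta}$ satisfies:
$\omega_{k}$ exists, and every tree on $\omega_{k}$ without an infinite branch has a rank function.
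\end{enumerate}
}
\end{definition}

In a nested model we can choose pairs $(\zeta_{i},s_{i})$ with the $s_{i}$ decreasing and,
after thinning out, the $\zeta_{i}$ nondecreasing. This is Welch's infinite depth $\Sigma_{2}$-nesting.
The least $k$-ranked ordinal is Hachtman's $\theta_{k-1}$, the least $\theta$ for which $L_{\theta}$
satisfies that $\mathcal{P}^{k}(\omega)$ exists and all well-founded trees are ranked.
We quote the following results, relativized to $p$.

\begin{theorem}\label{th:quoted}
The following are provable in $\Pi^{1}_{1}\CA$.
\begin{enumerate}
\item\label{th:quoted1}
{\rm (Welch \cite{Welch15}; cf.\ Hachtman \cite{Hachtman19} for the base theory.)}
If there is a nested model, then $\Sigma^{0}_{3}(p)\Det$ holds.
\item\label{th:quoted2}
{\rm (Hachtman \cite{Hachtman17}.)}
Let $k\geq 1$, and let $\theta$ be the least $k$-ranked ordinal. Then every $\Sigma^{0}_{k+3}(p)$ game
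has a winning strategy in $L_{\theta+1}$.
\end{enumerate}
\end{theorem}

$\Sigma^{0}_{3}(p)\Det$ also holds if some level is not locally countable.
Indeed the reals of that level then form a $\beta$-model of second-order arithmetic,
in which Davis's proof \cite{Davis} can be carried out, and its winning strategies are really winning.

Fix $k\geq 0$ from now on. It will be $n-3$.

\begin{definition}
{\rm Let $T$ be a complete consistent theory containing $\KP+(V=L)$ and the true sentences
$m\in\dot{p}$, $m\notin\dot{p}$.
If $k=0$, we also require that $T$ contain the sentence `every level is locally countable'.
The definable elements of any model of $T$ form an elementary submodel $M_{T}$.
We call $T$ \emph{good} if $M_{T}$ is an $\omega$-model.}
\end{definition}

We represent the elements of $M_{T}$ by their definitions, which we call \emph{terms}.
Then $T$ computes the elementary diagram of $M_{T}$, and goodness is a $\Pi^{0}_{2}(p)$ property of $T$.

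\begin{proposition}\label{prp:stages}
Let $L_{\beta}$ be admissible, and let $B\in L_{\beta}$ be a tree on an ordinal which has neither a rank function nor
an infinite branch in $L_{\beta}$. Let $B^{\xi}$ be the set of nodes of rank less than $\xi$.
Then $B^{\xi}\neq B^{\xi+1}$ for all $\xi<\beta$.
\end{proposition}
\bprf
The sets $B^{\xi}$ are defined by $\Sigma$-recursion. Suppose $B^{\xi}=B^{\xi+1}$.
If $B^{\xi}=B$, there is a rank function in $L_{\beta}$.
Otherwise $B\setminus B^{\xi}$ is a nonempty tree without leaves, whose leftmost branch is in $L_{\beta}$.
\eprf

\section{Descending sequences}\label{sect:descent}

Throughout this section $\alpha$ is as in Proposition \ref{prp:alpha}, and $\lambda=\alpha+\omega$.
$T$ is a good theory such that $M=M_{T}$ is ill-founded and $\beta=\beta(M)\leq\alpha$.

An object is \emph{$j$-computable} if it is computable from $(T\oplus z)^{(j)}$ for some real $z\in L_{\lambda}$.
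We refer to the elements of $L_{\beta}$ by numbers, through a fixed surjection $\omega\to L_{\beta}$ in $L_{\lambda}$.
Thus the elementary diagram of $L_{\beta}$ is $0$-computable, and so is every subset of $L_{\beta}$
that belongs to $L_{\lambda}$.
A \emph{descent} is an infinite descending sequence of ordinals of $M$, given by terms.
Note that an ill-founded tree on an ordinal which belongs to $L_{\alpha}$ has a branch in $L_{\lambda}$,
since its leftmost branch is definable over the admissible set $L_{\alpha}$.

\begin{lemma}\label{lem:descent}{\rm (Descent)}\\
If $k=0$, assume that $M$ is not nested. If $k\geq 1$, assume that no $\theta\leq\alpha$ is $k$-ranked.
Then there is a $k$-computable descent.
\end{lemma}

The proof occupies the rest of this section.

\subsection{The case $k=0$}

\begin{lemma}\label{lem:collapse}{\rm (Collapsing)}\\
Let $k=0$, and let $s$ be a nonstandard limit ordinal of $M$.
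Suppose that every $\Sigma_{2}$-sentence true in $L_{s}^{M}$ is true in $L_{\beta}$.
Then $M\models L_{\zeta}\prec_{\Sigma_{2}}L_{s}$ for some standard $\zeta$.
\end{lemma}
\bprf
Apply Lemma \ref{lem:name}.\ref{lem:name2} to $L_{s}$ inside $M$, obtaining $\zeta\leq s$.
It suffices to show that every infinite $\xi<\zeta$ is standard.

By elementarity $L_{\zeta}^{M}$ contains a relation $r$ on $\omega$ together with an isomorphism of $r$ with $\xi$.
Let $N$ be a formula naming $r$ in $L_{s}^{M}$. Consider the $\Sigma_{2}$-sentences
\[
\exists x[N(x)\land x\mbox{ is a relation on $\omega$ isomorphic to an ordinal}],
\]
\[
\exists x[N(x)\land(i,j)\in x]\quad\mbox{for }(i,j)\in r,\qquad
\exists x[N(x)\land(i,j)\notin x]\quad\mbox{for }(i,j)\notin r.
\]
They hold in $L_{s}^{M}$, and hence in $L_{\beta}$.
By Lemma \ref{lem:name}.\ref{lem:name1} they have one and the same witness in $L_{\beta}$.
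That witness is a true well-order and has the same pairs as $r$. So $\xi$ is standard.
\eprf

\noindent{\bf Proof} of Lemma \ref{lem:descent} for $k=0$.
As $M$ is not nested, there is a nonstandard limit ordinal $s_{0}$ such that no nonstandard $L_{s}^{M}$ with
$s\leq s_{0}$ has a standard $\Sigma_{2}$-elementary sublevel.
Suppose a nonstandard limit ordinal $s_{i}\leq s_{0}$ is given.
By Lemma \ref{lem:collapse} some $\Sigma_{2}$-sentence $\exists x\,\pi(x)$ is true in $L_{s_{i}}^{M}$
and false in $L_{\beta}$. Using $T$ and $\Th(L_{\beta})$ we can find one.
We can then find $t<s_{i}$ and $x\in L_{t}^{M}$ with $L_{s_{i}}^{M}\models\pi(x)$.

If $x$ were in $L_{\beta}$, the $\Pi_{1}$-formula $\pi(x)$ would hold there. So $t$ is nonstandard.
The largest limit ordinal $s_{i+1}\leq t$ is nonstandard too, because $M$ is an $\omega$-model.
The sequence $(s_{i})_{i}$ is a $0$-computable descent.
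\eprf

\subsection{Locating standard sets}

Let $\kappa_{j}$ be $\omega_{j}$ in the sense of $L_{\beta}$ if this exists, and $\beta$ otherwise.
To \emph{locate} $x\in L_{\beta}$ is to find a term denoting $x$ in $M$.

\begin{lemma}\label{lem:locate}
The elements of $L_{\kappa_{j}}$ can be located by a $j$-computable function.
\end{lemma}
\bprf
By induction on $j$. For $j=0$ the sets are hereditarily finite and have explicit definitions.
In the induction step we may assume $\kappa_{j}<\beta$. Fix a term for $\kappa_{j}$.

Given $x\in L_{\kappa_{j+1}}$, search $L_{\beta}$ for a relation $r\subset\kappa_{j}\times\kappa_{j}$
isomorphic to the $\in$-relation on the transitive closure of $\{x\}$, and for the point $\xi$ corresponding to $x$.
All members of $\kappa_{j}\times\kappa_{j}$ are located $j$-computably.
Hence one more jump decides whether a term denotes a subset of $\kappa_{j}\times\kappa_{j}$ with the same members as $r$.
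Find such a term. It denotes $r$ by Extensionality.
Finally, use $T$ to find a term for the image of $\xi$ under the Mostowski collapse of $r$.
\eprf

Now let $k\geq 1$. We dispose of two cases of Lemma \ref{lem:descent}.
\medskip

\noindent{\bf Case 1}. $L_{\beta}$ has at most $k-2$ uncountable cardinals.

Then $\kappa_{k-1}=\beta$. By Lemma \ref{lem:locate} the set of terms for standard ordinals is
$(k-1)$-computably enumerable. So the set of terms for nonstandard ordinals is $k$-computable.
There is no least nonstandard ordinal, and a search yields a descent.
\medskip

\noindent{\bf Case 2}. $L_{\beta}$ has at least $k$ uncountable cardinals.

Since $\beta$ is not $k$-ranked, there is a tree $B\in L_{\beta}$ on $\kappa_{k}$ as in Proposition \ref{prp:stages}.
By overspill $M\models B^{s}\neq B^{s+1}$ for some nonstandard $s$. So some node $u$ of $B$ has nonstandard rank in $M$.
The subtree of $B$ through $u$ is therefore really ill-founded, and it has a branch in $L_{\lambda}$.
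Every extension of $u$ in $B$ has a rank in $M$.
Locating the nodes on the branch and taking their ranks, we obtain a $k$-computable descent.

\subsection{Classes coded at the cut}

\noindent{\bf Case 3}. $L_{\beta}$ has exactly $k-1$ uncountable cardinals.

Then $\kappa_{k}=\beta$, so all elements of $L_{\beta}$ are located $k$-computably.
\emph{Assume in this subsection that there is no $k$-computable descent.}
We shall construct a $k$-ranked $\theta\leq\alpha$.

A set $A\subset L_{\beta}$ is \emph{coded} by $a\in M$ if $A=a\cap L_{\beta}$.

\begin{proposition}\label{prp:regular}
No map from an ordinal $\mu<\beta$ onto $\beta$ is coded.
\end{proposition}
\bprf
Let $a$ code such a map. In $M$, send each $\xi<\mu$ to the least ordinal $\eta$ with $(\xi,\eta)\in a$.
This function is the given map. Its range would be a set of $M$ consisting of exactly the standard ordinals.
\eprf

Let $A$ be a tree of finite sequences from $L_{\beta}$, coded by $a$.
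For an ordinal $s$ of $M$, let $a_{s}$ be the set of finite sequences in $a$ all of whose entries are in $L_{s}^{M}$.
For standard $s$ this is a subtree of $A$, which we also write $A_{s}$.
The \emph{kernel} of a well-founded tree is the unique set $K$ of nodes such that
\[
u\in K\ \Longleftrightarrow\ \mbox{no child of $u$ is in $K$}.
\]

\begin{lemma}\label{lem:wf}
Let $A\in L_{\alpha}$ be a coded tree on $\beta$ such that $A_{s}$ has a rank function in $M$ for every $s<\beta$.
Then $A$ is well-founded.
\end{lemma}
\bprf
By overspill, for some nonstandard $s$ the set $a_{s}\supset A$ is a tree with a rank function in $M$.
A branch of $A$ in $L_{\lambda}$ would give a $k$-computable descent, as in Case 2.
\eprf

\begin{lemma}\label{lem:kernel}{\rm (Lifting)}\\
Let $A$ be a coded well-founded tree whose kernel $K$ belongs to $L_{\lambda}$. Then $K$ is coded.
\end{lemma}
\bprf
For standard $s$ the tree $a_{s}$ is really well-founded, so it has a rank function in $M$.
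By overspill there is a nonstandard $s_{0}$ such that $a_{s_{0}}$ is a tree with a rank function $r\in M$.
For $s\leq s_{0}$ let $K_{s}\in M$ be the kernel of $a_{s}$, computed in $M$.

Suppose that $K$ is not coded. We claim that
\begin{equation}\label{eq:dis}
\mbox{for each nonstandard }s\leq s_{0}\mbox{ there is a }u\in K\mbox{ with }u\in a_{s}\setminus K_{s}.
\end{equation}
Indeed $K$ and $K_{s}$ differ at some node $v\in A$. If $v\in K$, take $u=v$.
Otherwise $v\in K_{s}\setminus K$. Then $v$ has a child $u\in K$, and $u\notin K_{s}$ because $v\in K_{s}$.

A \emph{stack} is a sequence $(u_{0},v_{0}),\ldots,(u_{m-1},v_{m-1})$, with $m\geq 0$,
together with ordinals $s_{0}>s_{1}>\cdots>s_{m}$ of $M$, such that for each $i<m$:
\begin{enumerate}
\item $u_{i}\in K$ and $u_{i}\in a_{s_{i}}\setminus K_{s_{i}}$;
\item $v_{i}\in K_{s_{i}}$ is a child of $u_{i}$;
\item $s_{i+1}$ is the largest ordinal such that the last entry of $v_{i}$ is not in $L^{M}_{s_{i+1}}$.
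\end{enumerate}
We make no attempt to decide which $s_{i}$ are nonstandard.
A \emph{move} selects an $i\leq m$ and a node $u\in K$ with $u\in a_{s_{i}}\setminus K_{s_{i}}$,
subject to $r(u)<r(u_{i})$ in case $i<m$.
It replaces the pairs from position $i$ on by the single pair $(u,v)$, where $v$ is a child of $u$ in $K_{s_{i}}$.
The result is again a stack.

Every stack admits a move. If $s_{m}$ is nonstandard, use (\ref{eq:dis}) with $i=m$.
Otherwise choose $i<m$ such that $s_{i}$ is nonstandard and $s_{i+1}$ is standard.
Then $v_{i}\in L_{\beta}$, so $v_{i}\in A$. Its parent $u_{i}$ is in $K$, so $v_{i}\notin K$, and $v_{i}$ has a child $u\in K$.
We have $u\in a_{s_{i}}$ because $s_{i}$ is nonstandard, and $u\notin K_{s_{i}}$ because $v_{i}\in K_{s_{i}}$.
Also $r(u)<r(u_{i})$.

Membership in $K$ is $0$-computable, and nodes are located $k$-computably. So a move can be found by a $k$-computable search.
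Starting from the empty stack we get a $k$-computable infinite sequence of stacks.

Let $R$ be a limit ordinal of $M$ above all values of $r$. Give a stack the weight
\[
R^{2s_{0}}\cdot r(u_{0})+\cdots+R^{2s_{m-1}}\cdot r(u_{m-1})+R^{2s_{m}+1},
\]
computed in $M$. A move at position $i$ keeps the first $i$ summands.
It replaces the others by $R^{2s_{i}}\cdot r(u)+R^{2s'+1}$ for some $s'<s_{i}$.
This sum is less than $R^{2s_{i}}\cdot(r(u)+1)$.
The latter ordinal is at most $R^{2s_{i}}\cdot r(u_{i})$ if $i<m$, and at most $R^{2s_{m}+1}$ if $i=m$.
Hence each move lowers the weight. The weights form a $k$-computable descent, contrary to our assumption.
\eprf

\begin{lemma}\label{lem:ramified}
Let $W$ be a coded well-order of type $\eta$ on a subset of $L_{\beta}$.
Suppose that either $\eta=1$, or $\beta<\alpha$ and $W\in L_{\alpha}$.
Then every subset of $L_{\beta}$ in $L_{\beta+\eta}$ is coded.
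\end{lemma}
\bprf
Use the ramified language for $L_{\beta+\eta}$ over $L_{\beta}$.
It has a constant for each element of $L_{\beta}$, and abstraction terms and ranked quantifiers for the stages above $\beta$,
which are indexed by the points of $W$. Its expressions are elements of $L_{\beta}$.
As usual each sentence unfolds into a conjunction or disjunction of sentences of smaller rank,
a quantifier ranging over the terms of lower stages, cf.\ \cite{Buchholz}.
By inserting negations we arrange that each sentence is true iff none of its immediate constituents is true.

Let $A$ be the tree of finite sequences of sentences in which each entry after the first is an immediate
constituent of the preceding one. It is well-founded, and $\langle\varphi\rangle$ is in its kernel $K$ iff $\varphi$ is true.
Whether a sequence belongs to $A$ is settled by its syntax and by finitely many questions about $W$, $\in$ and $\dot{p}$.
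Therefore the same definition, applied in $M$ to a code of $W$ and restricted to a nonstandard level, gives a code of $A$.

If $\eta=1$, then $K$ is definable from the satisfaction relation of $L_{\beta}$, so $K\in L_{\beta+\omega}\subset L_{\lambda}$.
In the other case $A\in L_{\alpha}$, and $K\in L_{\alpha}$ by admissibility.
So $K$ is coded by Lemma \ref{lem:kernel}.
Each subset of $L_{\beta}$ in $L_{\beta+\eta}$ has the form $\{x:\langle x\in t\rangle\in K\}$ for a ramified term $t$,
and is therefore coded too.
\eprf

\noindent{\bf Proof} of Lemma \ref{lem:descent} in Case 3.
If $\beta=\alpha$, then $L_{\beta+1}$ contains a map from $\omega$ onto $\beta$.
This contradicts Lemma \ref{lem:ramified} for $\eta=1$ and Proposition \ref{prp:regular}. So $\beta<\alpha$.

Let $\theta\leq\alpha$ be the supremum of the types of the coded well-orders that belong to $L_{\alpha}$.
These orders include the natural order of $\beta$, and they are closed under sums and products.
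Hence $\theta>\beta$, and $\theta$ is closed under addition and multiplication.
By Lemma \ref{lem:ramified} every subset of $L_{\beta}$ in $L_{\theta}$ is coded.
By Proposition \ref{prp:regular}, $\beta$ is a cardinal in $L_{\theta}$.
By condensation all bounded subsets of $\beta$ in $L_{\theta}$ lie in $L_{\beta}$.
As $L_{\beta}$ has exactly $k-1$ uncountable cardinals, $\beta$ is $\omega_{k}$ in $L_{\theta}$.

Let $A\in L_{\theta}$ be a tree on $\beta$ with no infinite branch in $L_{\theta}$.
For $s<\beta$ we have $A_{s}\in L_{\beta}$.
If $A_{s}$ had no rank function in $L_{\beta}$, then Proposition \ref{prp:stages} would give an injection of $\beta$ into $A_{s}$
definable over $L_{\beta}$. This is impossible since $\beta$ is a cardinal in $L_{\theta}$.
So $A$ is well-founded by Lemma \ref{lem:wf}.
Its Kleene--Brouwer order is a coded well-order in $L_{\alpha}$, so the rank of $A$ is less than $\theta$.
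By the closure properties of $\theta$, the rank function of $A$ belongs to $L_{\theta}$.

Thus $\theta$ is $k$-ranked, contradicting the hypothesis of Lemma \ref{lem:descent}.
\eprf

\section{Proof of Theorem \ref{th:main}}\label{sect:proof}

One direction is Proposition \ref{prp:martin}.
For the other, let $k=n-3$ and assume that $\Sigma^{0}_{k+3}(p)\Det$ fails.
By Theorem \ref{th:quoted} and the observation following it, the situation is as follows.
If $k=0$, no model is nested and every level is locally countable. If $k\geq 1$, no ordinal is $k$-ranked.

Let $X_{k}$ be the set of reals $y$ for which there is a good theory $T\equiv_{T}y\oplus p$ such that
\begin{equation}\label{eq:X}
(y\oplus p)^{(k)}\mbox{ computes no infinite descending sequence of ordinals of }M_{T}.
\end{equation}
This set is closed under Turing equivalence.
For given indices, the conditions that $T$ is good and $T\equiv_{T}y\oplus p$ are $\Pi^{0}_{2}(p)$.
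That a given index computes an infinite descending sequence from $(y\oplus p)^{(k)}$ is $\Pi^{0}_{k+2}(p)$.
So (\ref{eq:X}) is $\Pi^{0}_{k+3}(p)$, and $X_{k}$ is $\Sigma^{0}_{k+4}(p)$.

Suppose that $X_{k}$ has a base. The bases form a $\Pi^{1}_{1}(p)$ set, so by Shoenfield's theorem there is a base $x\in L$.
Take $\alpha$ for $x$ as in Proposition \ref{prp:alpha}, and put $\lambda=\alpha+\omega$.
We reach a contradiction by finding reals above $x$ both inside and outside $X_{k}$.

The theory $\Th(L_{\alpha})$ is good, and its model is $L_{\alpha}$ itself.
It computes $x$ and $p$, since $L_{\alpha}$ is pointwise definable. It belongs to $X_{k}$, since $L_{\alpha}$ is well-founded.

Next apply Proposition \ref{prp:bound} to the reals of $L_{\lambda}$, and obtain $y$. Then $x\oplus p\leq_{T}y$.
Suppose that a good theory $T\equiv_{T}y$ witnesses $y\in X_{k}$. Let $M=M_{T}$ and $\beta=\beta(M)$.

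$T$ computes a list $f_{0},f_{1},\ldots$ of all functions $\omega\to\omega$ in $M$.
So $y$ computes
\[
g(m)=1+\max_{i\leq m}f_{i}(m),
\]
which no $f_{i}$ bounds. But some function in $L_{\lambda}$ bounds $g$.
Hence $L_{\lambda}\not\subset M$, that is, $\beta<\lambda$. Since $\beta$ is admissible, $\beta\leq\alpha$.

If $M$ were well-founded, then $T=\Th(L_{\beta})\in L_{\lambda}$.
The jump of $T$ would then be in $L_{\lambda}$, and so be computable from $y\equiv_{T}T$, which is absurd.
So $M$ is ill-founded, and Lemma \ref{lem:descent} applies.
It gives a descent computable from $(T\oplus z)^{(k)}$ for some $z\in L_{\lambda}$.
As $T\oplus z\leq_{T}y$, this contradicts (\ref{eq:X}). Therefore $y\notin X_{k}$.

Thus $X_{k}$ has no base, and $\Sigma^{0}_{k+4}(p)\TD$ fails.
\eprf

\noindent
The proof also determines where bases first appear in the constructible hierarchy.

\begin{cor}
Let $k\geq 1$, and let $\theta$ be the least $k$-ranked ordinal.
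Every $\Sigma^{0}_{k+4}(p)$ set closed under Turing equivalence has a base in $L_{\theta+1}$,
while $X_{k}$ has no base in $L_{\theta}$.
\end{cor}
\bprf
The first assertion follows from Theorem \ref{th:quoted}.\ref{th:quoted2} and the proof of Proposition \ref{prp:martin}.
For a real $x\in L_{\theta}$, the ordinal $\alpha$ of Proposition \ref{prp:alpha} is less than $\omega_{1}$ of $L_{\theta}$.
So no ordinal up to $\alpha$ is $k$-ranked, and this is all that the argument above requires.
\eprf

\noindent
{\bf Problem}.
We have treated neither the $\Delta$-classes nor the transfinite levels of the Borel hierarchy.
For $n\geq 3$, does $\Delta^{0}_{n+1}\TD$ imply $\Delta^{0}_{n}\Det$ over $\Pi^{1}_{1}\CA$?
What is the strength of Turing determinacy at the levels $\Sigma^{0}_{\omega+1}$, $\Sigma^{0}_{\omega+2}$ and $\Sigma^{0}_{\omega+3}$?

\end{document}
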